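\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Tw}{Tw}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand*\define[1]{\textbf{#1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

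\title{A Converse to the Cylinder Deformation Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $X=(X,\omega)$ be a translation surface, and let $\Sigma$ be its set of zeros and marked points. By the theorems of Eskin, Mirzakhani, and Mohammadi \cite{EM,EMM}, the closure $\cM$ of the $\GL^+(2,\R)$-orbit of $X$ is given by real linear equations in period coordinates, and Filip \cite{Filip} proved that it is algebraic. These theorems do not say what the equations are for a given $X$. The main source of tangent vectors to $\cM$ is Wright's Cylinder Deformation Theorem \cite{Wright}. We show that, for every $X$, the cylinders of $X$ account for the whole tangent space.

Write $H(X)=H^1(X,\Sigma;\R)$. Let $T_X\subset H(X)$ be the real subspace whose complexification is the tangent space to $\cM$ at $X$. It contains the plane $V_0$ spanned by $\re\omega$ and $\im\omega$.

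\begin{defn}
Let $\cC=\{C_1,\dots,C_k\}$ be a set of parallel cylinders on $X$, oriented in the same direction. Let $C_i$ have core curve $\gamma_i$, circumference $c_i$, height $h_i$ and modulus $m_i=h_i/c_i$, and let $\alpha_i\in H^1(X,\Sigma;\Z)$ be the class dual to $\gamma_i$. Let $R(\cC)\subset\R^k$ be the smallest subspace defined over $\Q$ that contains $(m_1,\dots,m_k)$. The \define{twist space} of $\cC$ is
\[
\Tw(\cC):=\Big\{\sum_i t_ic_i\alpha_i : t\in R(\cC)\Big\}.
\]
It contains the \define{standard twist} $\eta_\cC=\sum_i h_i\alpha_i$.
\end{defn}

\begin{defn}
Let $V\subset H(X)$ be a subspace containing $V_0$. Two cylinders are \define{$V$-parallel} if their core curves are proportional as linear functionals on $V$. An equivalence class for this relation is a \define{$V$-class}. We call $V$ \define{saturated} if $\Tw(\cC)\subset V$ for every $V$-class $\cC$ on $X$.
\end{defn}

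A $V_0$-class is the set of all cylinders in one direction. Starting from $V_0$, we define
\[
V_{j+1}:=V_j+\sum_{\cC\text{ a $V_j$-class}}\Tw(\cC).
\]
This construction refers neither to $\cM$ nor to any surface other than $X$.

\begin{lemma}\label{smallest}
The sequence $V_j$ stabilizes at the smallest saturated subspace $V$. Moreover, $V$ is the sum of $V_0$ and the twist spaces of the $V$-classes.
\end{lemma}
\begin{proof}
If $V_0\subset U\subset U'$, then a $U$-class $\cC$ is a disjoint union of $U'$-classes $\cC_l$. The space $\bigoplus_l R(\cC_l)$ is defined over $\Q$ and contains the vector of moduli, so it contains $R(\cC)$. Therefore
\begin{equation}\label{refine}
\Tw(\cC)\subset\sum_l\Tw(\cC_l).
\end{equation}
By induction, a saturated subspace contains every $V_j$. The sequence stabilizes for dimension reasons, and its limit $V$ is saturated. The last statement is \eqref{refine} with $U=V_j$ and $U'=V$.
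\end{proof}

Our main result is the following.

\begin{thm}\label{main}
For every translation surface $X$, the smallest saturated subspace of $H(X)$ is $T_X$.
\end{thm}

The Cylinder Deformation Theorem implies that $T_X$ is saturated, so the content of Theorem \ref{main} is that nothing smaller is. The difficulty comes from special surfaces, such as those with algebraic periods. On such a surface, cylinders can be parallel without staying parallel in $\cM$, and their moduli can satisfy rational relations that do not hold on $\cM$. A priori this could happen in every direction at once.

\begin{ex}
Standard twists alone are not enough. Let $X$ be $\R^2/\Z^2$ with marked points $(0,0)$ and $(\sqrt2,\sqrt3)$. Every cylinder direction is periodic, so the standard twist of every $V_0$-class lies in $V_0$. However, the two horizontal cylinders have incommensurable moduli, so $V_1=H(X)$.
\end{ex}

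\begin{defn}
A direction is \define{parabolic} if it is a union of cylinders with commensurable moduli, together with their boundaries. A surface is \define{completely parabolic} if every direction that contains a cylinder is parabolic. It is a \define{lattice surface} if its stabilizer in $\SL(2,\R)$ is a lattice.
\end{defn}

Veech \cite{Veech} proved that lattice surfaces are completely parabolic. Smillie and Weiss asked whether the converse is true \cite[Question 5]{SW07}, and they proved it under an additional uniformity hypothesis \cite{SW10}. Lanneau, Nguyen, and Wright \cite{LNW} proved it for surfaces that lie in a non-arithmetic orbit closure of rank one. To our knowledge the case of higher rank has remained open; see \cite[Section 3]{DR}.

\begin{cor}\label{parabolic}
Every completely parabolic translation surface is a lattice surface.
\end{cor}
\begin{proof}
The twist space of a parabolic direction is a line in $V_0$. Thus $V_0$ is saturated, and $T_X=V_0$ by Theorem \ref{main}. The orbit of $X$ is then closed, and Smillie's theorem (see \cite{SW04}) shows that $X$ is a lattice surface.
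\end{proof}

Theorem \ref{main} also gives a local test for a linear subspace of period coordinates to be an orbit closure.

\begin{cor}\label{local}
Let $V\subset H(X)$ contain $V_0$, and let $B$ be a small ball about $[\omega]$ in $V\otimes\C$, regarded as a family of translation surfaces. Suppose that for every $Y\in B$ and every direction, the twist space of the set of all cylinders of $Y$ in that direction lies in $V$. Then $B$ is contained in an orbit closure of complex dimension $\dim V$.
\end{cor}
\begin{proof}
By Lemma \ref{generic} below, there is $Y\in B$ whose orbit closure contains $B$, and on which parallel cylinders are $V$-parallel. The first property gives $V\subset T_Y$. The second shows that $V$ is saturated for $Y$, so $T_Y\subset V$ by Theorem \ref{main}.
\end{proof}

The \texttt{flatsurf} software bounds orbit closures from below by collecting cylinder deformations one direction at a time. Delecroix and R\"uth asked whether this procedure eventually finds all of $T_X$. In \cite[Question 3.1]{DR} only the surface $X$ is used. We take the output of a direction to be the full twist space of the cylinders in that direction, so this version computes $V_1$. In \cite[Question 3.2]{DR} one may also deform $X$ in the directions found so far. To state this version, fix a small ball $B$ about $X$ in period coordinates and let $W_0=V_0$. Let $W_{j+1}$ be spanned by $W_j$ and the twist spaces of all directions on all surfaces in $B\cap(W_j\otimes\C)$. We answer both questions.

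\begin{cor}\label{deform}
For every $X$, we have $W_j=T_X$ for large $j$.
\end{cor}
\begin{proof}
Lemma \ref{T-saturated} below and \eqref{refine} show by induction that $W_j\subset T_X$. The limit $W$ of the sequence satisfies the hypothesis of Corollary \ref{local}. Hence $X$ lies in an orbit closure of dimension $\dim W$, and $\dim T_X\le\dim W$.
\end{proof}

\begin{thm}\label{counterexample}
There is a surface in $\cH^{\mathrm{hyp}}(4)$ with $\dim T_X=6$ and $\dim V_1\le4$.
\end{thm}

Computer evidence for a negative answer to the first question, found by Harper, Wan, and Yang and communicated by Apisa, is reported in \cite{DR}. Theorem \ref{main} shows that the failure is repaired without moving $X$. It is enough to use the tangent vectors already found to separate parallel cylinders.

The proof has a parallel in Zhang's classification of quasidiagonals \cite{Zhang}. A quasidiagonal is an invariant subvariety of a product of two strata in which the absolute periods of each side locally determine those of the other \cite{ChenWright}. Zhang observed that the cylinder classes of the two sides then correspond, and in his base case he determined the linear relation by showing that corresponding cylinders have the same moduli \cite[Lemmas 2.15 and 3.4]{Zhang}. We make a similar comparison between a saturated subspace $V$ and a Galois conjugate $V^\sigma$. The second space need not parametrize translation surfaces. Still, its periods are determined by those of $V$, it has the same cylinder classes, and it contains twists with the same moduli. Since moduli are positive, this bounds all conjugates of the projection onto $V$, and an algebraic object with bounded conjugates and bounded denominators has only finitely many possible values. For an actual orbit closure, such bounds follow from Filip's theorem that the projection is a morphism of Hodge structures \cite{Filip}. Here we obtain them before knowing that $V$ is tangent to anything closed.

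Our proof uses the density statements of \cite{EMM}, and it is not effective. Corollary \ref{decidable} decides whether $T_X=V_0$, but we do not give a stopping rule in general.

\begin{question}
For $X$ with algebraic periods, is there a computable bound on the circumferences of the cylinders needed to span $T_X$?
\end{question}

\textbf{Organization:} Section 2 recalls the results that we use and proves the lemmas on cylinders and Galois conjugates. Section 3 treats the smallest case, where the argument reduces to a statement about areas. Theorem \ref{main} is proved in Section 4. The appendix, Section 5, proves Theorem \ref{counterexample}.

\section{Background}

Cylinders are maximal and contain no point of $\Sigma$. As usual, we pass to a finite cover of the stratum so that it is a manifold. In a period chart we identify the spaces $H(Y)$ for different $Y$, and we give a cylinder the same name on all nearby surfaces. We also identify $H(gX)$ with $H(X)$ for $g\in\GL^+(2,\R)$. The matrix $g$ multiplies the circumferences in a given direction by a common factor, and likewise the moduli. Thus $V$-classes, the spaces $R(\cC)$, and twist spaces do not change along an orbit.

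Let $p:H(X)\to H^1(X;\R)$ be the forgetful map, and let $\langle u,v\rangle=\int_Xp(u)\wedge p(v)$. For a cylinder $C$ in direction $\theta$, with core curve $\gamma$ and height $h$, the class $\alpha_C$ is represented by the form that equals $\im(e^{-i\theta}\omega)/h$ on $C$ and vanishes elsewhere. Hence
\begin{equation}\label{pairing}
\langle v,\alpha_C\rangle=v(\gamma).
\end{equation}
If $\cC$ is a $V$-class and $v\in V$, then $v(\gamma_i)/c_i$ does not depend on $i$.

\subsection{Invariant Subvarieties}

Let $g_t=\operatorname{diag}(e^t,e^{-t})$, and let $r_\phi$ be rotation by $\phi$.

\begin{thm}\label{magic}
Let $\cM$ be the orbit closure of $X$.
\begin{enumerate}
\item In period coordinates, $\cM$ is locally a finite union of complex subspaces of the same dimension that are defined over $\R$. A stratum contains only countably many orbit closures \cite[Theorem 2.1 and Proposition 2.16]{EMM}.
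\item Suppose $X$ has unit area. For every nonempty open subset $\cU$ of the unit area locus of $\cM$ and every interval $I$, there are $\phi\in I$ and arbitrarily large $t$ with $g_tr_\phi X\in\cU$. This follows from the equidistribution of sectors \cite[Theorem 2.6]{EMM}.
\item The form $\langle\cdot,\cdot\rangle$ is nondegenerate on $p(T_X)$ \cite[Theorem 1.4]{AEM}.
\end{enumerate}
\end{thm}

In (2), the angle $\phi$ may depend on $t$. We call a point of $\cM$ \define{smooth} if $\cM$ is a single subspace near it. The other points form a closed, invariant, nowhere dense set, so $X$ is smooth. The \define{tangent space} at a smooth point will mean the real subspace whose complexification is $\cM$ near that point.

\begin{lemma}\label{generic}
Let $V\subset H(X)$ contain $V_0$, and let $B$ be a small ball about $[\omega]$ in $V\otimes\C$. There is $Y\in B$ such that the orbit closure of $Y$ contains $B$, and any two saddle connections or core curves that are parallel on $Y$ are proportional as functionals on $V$.
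\end{lemma}
\begin{proof}
By Theorem \ref{magic}(1), an orbit closure either contains $B$ or meets it in a closed nowhere dense set. If two classes in $H_1(X,\Sigma;\Z)$ are not proportional on $V$, their periods are parallel only on a proper real quadric in $B$. Choose $Y$ outside these countably many nowhere dense sets.
\end{proof}

\subsection{Cylinder Deformations}

\begin{thm}[Wright {\cite[Theorem 5.1]{Wright}}]\label{CDT}
Let $Y$ be a smooth point of an orbit closure $\cM$, with tangent space $T$, and let $\cC$ be a $T$-class on $Y$. If the cylinders of $\cC$ are sheared, or stretched in height, by a common factor and the rest of $Y$ is left unchanged, then the resulting surface lies in $\cM$.
\end{thm}

The next lemma is well known; compare \cite{Wright,MW}.

\begin{lemma}\label{T-saturated}
In the setting of Theorem \ref{CDT}, $T$ is saturated for $Y$.
\end{lemma}
\begin{proof}
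Rotate so that $\cC$ is horizontal. Twisting each $C_i$ by $t_i$ full turns adds $\sum t_ic_i\alpha_i$ to $\re\omega$, and it defines a continuous map from $\R^k/\Z^k$ to the stratum. The shears in Theorem \ref{CDT} are the image of the line spanned by $(m_1,\dots,m_k)$. The closure of this line is the subtorus with tangent space $R(\cC)$. Since $\cM$ is closed, it contains the image of this subtorus, so $\Tw(\cC)\subset T$.
\end{proof}

We will need to bound relative periods by an integral over the surface. This is possible for forms that are invariant under a straight line flow.

\begin{lemma}\label{flowbox}
Fix a surface $Y_0$ and a norm on $H(Y_0)$. There are a neighborhood $\cU$ of $Y_0$ and a constant $A$ with the following property. Let $Y\in\cU$, and let $f:Y\to\R$ be constant on each cylinder in direction $\theta$ and constant on the complement of these cylinders. Then the class $u$ of $f\cdot\im(e^{-i\theta}\omega)$ satisfies
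\[
\|u\|\le A\int_Y|f|\,d\!\area.
\]
\end{lemma}
\begin{proof}
Triangulate $Y_0$ by saddle connections. We may take $\|u\|=\max|u(\delta)|$, where $\delta$ ranges over the edges. Choose $\cU$ so that the triangulation persists with edge lengths and angles bounded below. Then there is $A$ such that a straight segment of length one on any $Y\in\cU$ crosses at most $A$ edges, counted with multiplicity.

Let $\delta$ be an edge that is not in direction $\theta$. Flowing in direction $\theta$ gives a map $\delta\times[0,1]\to Y$, defined almost everywhere, that is at most $A$ to one. It pulls the area form back to $|\im(e^{-i\theta}\omega)|\,dt$, and $f$ is constant along flow lines. Therefore
\[
|u(\delta)|\le\int_\delta|f|\,|\im(e^{-i\theta}\omega)|\le A\int_Y|f|\,d\!\area.
\]
If $\delta$ is in direction $\theta$, then $u(\delta)=0$.
\end{proof}

\begin{lemma}\label{big}
For every direction $\theta$ there are $T_X$-classes $\cC_j$ on $X$ whose directions $\theta_j$ tend to $\theta$ and whose areas tend to $\area(X)$. Consequently, if $V_0\subset V\subset T_X$, then $V_0$ lies in the span of the standard twists of the $V$-classes.
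\end{lemma}
\begin{proof}
We may assume that $X$ has unit area. The surface $X$ has a cylinder \cite{Masur}. Stretch its $T_X$-class by a large factor, then rescale and rotate. By Theorem \ref{CDT}, for every $\epsilon>0$ we obtain a nonempty open set $\cU$ of smooth unit area points of $\cM$ with the following property. Each surface in $\cU$ has a set of cylinders of total area more than $1-\epsilon$ that stay parallel in $\cM$ and make an angle less than $\pi/4$ with the vertical.

If $g_tr_\phi X\in\cU$, the corresponding cylinders on $X$ are $T_X$-parallel, and they make an angle less than $e^{-2t}$ with the direction that $r_\phi$ sends to the vertical. The first statement now follows from Theorem \ref{magic}(2).

Let $\cD_j$ be the $V$-class containing $\cC_j$. Apply Lemma \ref{flowbox} on $X$ to the indicator function of the complement of $\cD_j$. It shows that $\im(e^{-i\theta_j}\omega)-\eta_{\cD_j}\to0$. The span of the standard twists is closed, so it contains $\im(e^{-i\theta}\omega)$ for every $\theta$.
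\end{proof}

\begin{lemma}\label{spanning}
There is an open ball $\cU$ of smooth points of $\cM$, with tangent space $T$, and there are cylinders $D_1,\dots,D_s$ that persist on $\cU$, such that $p(T)$ lies in the span of the classes $p(\alpha_{D_l})$.
\end{lemma}
\begin{proof}
For a surface $Y$, let $S(Y)$ be the span of $p(\alpha_C)$ over all cylinders $C$ on $Y$. Choose a smooth point $Y_0\in\cM$ at which $\dim S(Y_0)$ is maximal among smooth points, and choose cylinders $D_l$ that give a basis. They persist on a ball $\cU\subset\cM$ of smooth points about $Y_0$. By maximality, $S(Y)=S(Y_0)$ for all $Y\in\cU$.

If $Y\in\cU$ is in the orbit of $X$, then $p(\re\omega_Y)\in S(Y)$ by Lemma \ref{big}. These surfaces are dense in $\cU$, so the classes $\re\omega_Y$ span $T$.
\end{proof}

\subsection{Galois Conjugates}

The first lemma is the eigenvector computation from Thurston's construction \cite{Thurston}. Hubert and Lanneau \cite{HL} used it to show that certain trace fields are totally real.

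\begin{lemma}\label{real}
Let $V\supset V_0$, and let $\cC$ and $\cD$ be $V$-classes in different directions whose twist spaces lie in $V$. Suppose that the core curves of $\cC$ lie in one connected component of the union of the core curves of $\cC$ and $\cD$. Then $\Tw(\cC)$ is defined over a totally real number field.
\end{lemma}
\begin{proof}
It suffices to show that the ratios $c_i/c_1$ lie in a totally real number field, and we may assume that $\cC$ has at least two cylinders. Let $c$ and $d$ be the vectors of circumferences of $\cC$ and $\cD$. Let $E$ be the matrix of geometric intersection numbers of their core curves. All of these intersections have the same sign. Since moduli are positive, there are rational vectors $q\in R(\cC)$ and $q'\in R(\cD)$ with positive entries. Let $Q$ and $Q'$ be the corresponding diagonal matrices.

The class $\sum q_ic_i\alpha_i$ lies in $V$, so its values on the core curves of $\cD$ are proportional to $d$. In other words $E^tQc$ is a multiple of $d$. Symmetrically, $EQ'd$ is a multiple of $c$. Thus $c$ is a positive eigenvector of the rational matrix $F=EQ'E^tQ$.

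The matrix $F$ is nonnegative, and it is irreducible by the connectedness hypothesis. By the Perron--Frobenius theorem, the eigenvalue $\lambda$ of $c$ is simple, so $c_i/c_1\in\Q(\lambda)$. Finally, $Q^{1/2}FQ^{-1/2}$ is symmetric, so all conjugates of $\lambda$ are real.
\end{proof}

Let $V\subset H(X)$ be defined over a totally real number field $K$. For an embedding $\sigma:K\to\R$, let $V^\sigma$ be the real span of $\sigma(V\cap H^1(X,\Sigma;K))$. The next lemma says that $V$ and $V^\sigma$ behave like the two sides of a quasidiagonal.

\begin{lemma}\label{conjugate}
Let $V\supset V_0$ be defined over $K$, and let $\cC$ be a $V$-class with $\Tw(\cC)\subset V$. Then $r_i:=c_i/c_1$ lies in $K$, and the following hold for every $\sigma$.
\begin{enumerate}
\item $v(\gamma_i)=\sigma(r_i)\,v(\gamma_1)$ for all $v\in V^\sigma$.
\item $\sum_im_i\,\sigma(r_i)\,\alpha_i\in V^\sigma$, where the $m_i$ are the moduli on any surface in the orbit of $X$.
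\end{enumerate}
\end{lemma}
\begin{proof}
We have $v(\gamma_i)=r_iv(\gamma_1)$ for $v\in V$. Taking $v$ with coefficients in $K$ shows that $r_i\in K$, and applying $\sigma$ gives (1). If $t\in R(\cC)$ is rational, then $\sum t_ir_i\alpha_i\in V$ has coefficients in $K$, so $\sum t_i\sigma(r_i)\alpha_i\in V^\sigma$. By linearity the same holds for every $t\in R(\cC)$, and in particular for the vector of moduli.
\end{proof}

Note that the moduli in (2) are not conjugated. They are the actual moduli, so they are positive.

\section{Dimension 2}

Before proving Theorem \ref{main}, we give a direct proof of Corollary \ref{parabolic}. It contains the main mechanism and yields some extra information. The \define{area fraction} of a cylinder $C$ on $X$ is $\area(C)/\area(X)$.

\begin{thm}\label{areas}
Suppose that $X$ has at least two parabolic directions. Then the area fraction of a cylinder in a parabolic direction is an algebraic number all of whose conjugates lie in $(0,1]$. These area fractions take only finitely many values.
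\end{thm}
\begin{proof}
The twist spaces of two parabolic directions are lines that span $V_0$, and the union of the core curves in these two directions is connected. By Lemma \ref{real}, $V_0$ is defined over a totally real number field $K$. After applying an element of $\GL^+(2,\R)$, we may assume that all periods of $X$ lie in $K^2$.

Let $C_1,\dots,C_k$ be the cylinders in any parabolic direction. Then $r_i=c_i/c_1\in K$, and $q_i=m_i/m_1$ is a positive rational number. Since $\area(C_i)=m_ic_i^2$, for every $\sigma:K\to\R$ we have
\[
\sigma\left(\frac{\area(C_i)}{\area(X)}\right)=\frac{q_i\,\sigma(r_i)^2}{\sum_jq_j\,\sigma(r_j)^2}\in(0,1].
\]
The area of a cylinder is the determinant of two period vectors. Hence all area fractions lie in one finitely generated subgroup of $K$. Such a subgroup is discrete in $\prod_\sigma\R$, so it has only finitely many elements with all conjugates in $(0,1]$.
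\end{proof}

\begin{lemma}\label{finite-areas}
If the cylinders on $X$ have only finitely many area fractions, then $X$ is a lattice surface.
\end{lemma}
\begin{proof}
The area fraction of a cylinder is continuous on the stratum, and the orbit of $X$ is dense in $\cM$. Thus the area fractions on $\cM$ lie in a finite set, and they are locally constant. Let $T=T_X$, and choose $Y$ as in Lemma \ref{generic} with $V=T$. Let $\cC$ be a $T$-class on $Y$. Its closure is all of $Y$, since otherwise stretching it would change area fractions.

Let $C\in\cC$ have core curve $\gamma$ and area fraction $\kappa$. Let $\delta$ be any saddle connection that crosses $C$ once from one boundary component to the other. By the choice of $Y$, the boundary of $C$ stays parallel to $\gamma$ in $\cM$. Hence on nearby surfaces of $\cM$ the area of $C$ is the determinant of the periods of $\gamma$ and $\delta$. We obtain
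\[
u(\gamma)v(\delta)-v(\gamma)u(\delta)=\kappa\,\langle u,v\rangle
\]
for $(u,v)$ in an open subset of $T\times T$, and so for all $u,v\in T$.

The left side has rank at most two, so $\dim p(T)=2$ by Theorem \ref{magic}(3). If $v\in T\cap\ker p$, the identity shows that $v(\delta)=0$ for every such $\delta$ and every $C\in\cC$. These saddle connections connect all points of $\Sigma$, so $v=0$. Therefore $\dim T=2$, the orbit of $X$ is closed, and $X$ is a lattice surface by Smillie's theorem.
\end{proof}

Theorem \ref{areas} and Lemma \ref{finite-areas} together prove Corollary \ref{parabolic}. They also give a finite certificate for every surface with algebraic periods that is not a lattice surface.

\begin{cor}\label{decidable}
Let $X$ be given by polygons whose vertices have algebraic coordinates. Then $X$ fails to be a lattice surface if and only if the area fraction of some cylinder has a Galois conjugate of absolute value greater than $1$. In particular, there is an algorithm that decides whether $X$ is a lattice surface.
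\end{cor}
\begin{proof}
A lattice surface has no such cylinder by Theorem \ref{areas}. Conversely, the area fractions of $X$ lie in a finitely generated subgroup of a number field. If all their conjugates are bounded, there are only finitely many, and Lemma \ref{finite-areas} applies.

For the algorithm, run two searches at once. The first lists cylinders and stops at one as in the statement. The second lists elements of the stabilizer of $X$ and stops when finitely many of them cut out a Dirichlet polygon of finite area; see \cite{Mukamel}. Exactly one of the two searches stops.
\end{proof}

\section{Proof of Main Theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $V$ be the smallest saturated subspace. By Lemma \ref{T-saturated}, $V\subset T_X$. We will show that, as the orbit of $X$ returns to a fixed ball in $\cM$, the space $V$ returns in only finitely many positions.

\begin{claim}\label{field}
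$V$ is the sum of the twist spaces of the $V$-classes, and it is defined over a totally real number field $K$.
\end{claim}
\begin{proof}
The first statement follows from Lemmas \ref{smallest} and \ref{big}. For the second, let $\cC$ be a $V$-class. Choose a direction $\theta$ that contains no saddle connection, so that every infinite ray in this direction is dense. By Lemma \ref{big} there are closed geodesics whose directions tend to $\theta$. Any Hausdorff limit of these geodesics contains an infinite ray in direction $\theta$, so it is all of $X$. Hence there is a cylinder whose core curve crosses every cylinder of $\cC$. Apply Lemma \ref{real}, taking $\cD$ to be the $V$-class of this cylinder. It shows that $\Tw(\cC)$ is defined over a totally real number field. Finitely many twist spaces span $V$, and a compositum of totally real fields is totally real.
\end{proof}

\begin{claim}\label{symplectic}
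The form $\langle\cdot,\cdot\rangle$ is nondegenerate on $p(V)$.
\end{claim}
\begin{proof}
Suppose that $v\in V$ pairs to zero with all of $V$. For every $V$-class $\cC$, \eqref{pairing} gives
\[
0=\langle v,\eta_\cC\rangle=\sum_ih_iv(\gamma_i)=\frac{v(\gamma_1)}{c_1}\sum_ih_ic_i.
\]
Thus $\langle v,\alpha_C\rangle=0$ for every cylinder $C$ on $X$. The orbit of $X$ meets the ball of Lemma \ref{spanning}, so the classes $p(\alpha_C)$ span a space containing $p(T_X)$. Hence $v$ pairs to zero with $T_X$. Since $v\in T_X$, Theorem \ref{magic}(3) gives $p(v)=0$.
\end{proof}

Let $N=V\cap\ker p$, which is also defined over $K$. For each embedding $\sigma:K\to\R$, the form is nondegenerate on $p(V^\sigma)$, because its determinant in a conjugate basis is the conjugate of a nonzero element of $K$. We can therefore define
\[
\pi^\sigma:H^1(X;\R)\to V^\sigma/N^\sigma\subset H(X)/N^\sigma
\]
by requiring that $\langle v,\pi^\sigma(x)\rangle=\langle v,x\rangle$ for all $v\in V^\sigma$. Write $\pi$ for the map that belongs to $V$ itself. It is defined over $K$, and the maps $\pi^\sigma$ are its conjugates. We record two properties of $\pi$.
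\begin{enumerate}
\item[(a)] $\pi(p(v))=v \bmod N$ for all $v\in V$.
\item[(b)] There is an integer $n\geq1$ such that $\pi(H^1(X;\Z))$ lies in the image of $\frac1nH^1(X,\Sigma;\mathcal O_K)$.
\end{enumerate}

\begin{claim}\label{energy}
Let $Y$ be in the orbit of $X$, and let $C$ be a cylinder on $Y$ with direction $\theta$ and modulus $m$. For every $\sigma$, the class $\pi^\sigma(p(\alpha_C))$ is represented by a form $f\cdot\im(e^{-i\theta}\omega_Y)$, where $f$ is as in Lemma \ref{flowbox} and
\[
\int_Yf^2\,d\!\area\le\frac1m.
\]
\end{claim}
\begin{proof}
Let $\{C_1,\dots,C_k\}$ be the $V$-class of $C=C_1$. We measure circumferences, heights and moduli on $Y$. Put
\[
\rho_i=\sigma(c_i/c_1),\qquad S=\sum_im_i\rho_i^2,\qquad u=\frac1S\sum_im_i\rho_i\alpha_i.
\]
The $\rho_i$ are real and $\rho_1=1$, so $S\ge m_1=m$. By Lemma \ref{conjugate}(2), $u\in V^\sigma$. By \eqref{pairing} and Lemma \ref{conjugate}(1), every $v\in V^\sigma$ satisfies
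\[
\langle v,u\rangle=\frac1S\sum_im_i\rho_i^2\,v(\gamma_1)=v(\gamma_1)=\langle v,\alpha_C\rangle.
\]
Thus $u$ represents $\pi^\sigma(p(\alpha_C))$. It is the class of $f\cdot\im(e^{-i\theta}\omega_Y)$, where $f=\rho_i/(c_iS)$ on $C_i$ and $f=0$ elsewhere. Finally,
\[
\int_Yf^2\,d\!\area=\sum_i\frac{\rho_i^2}{c_i^2S^2}\,c_ih_i=\frac1{S^2}\sum_im_i\rho_i^2=\frac1S\le\frac1m.\qedhere
\]
\end{proof}

Let $\cU$, $T$ and $D_1,\dots,D_s$ be as in Lemma \ref{spanning}, and let $Y_0$ be the center of $\cU$. Shrink $\cU$ so that Lemma \ref{flowbox} holds on it, the areas of its surfaces are at most some $a$, and the moduli of the $D_l$ are at least some $\mu>0$.

For each $g\in\GL^+(2,\R)$ with $gX\in\cU$, we have an identification $H(X)=H(gX)=H(Y_0)$. It is induced by a homeomorphism, so it preserves the integral classes, the map $p$ and the pairing, and it takes $T_X$ to $T$. Let $V_g$, $N_g$ and $\pi_g^\sigma$ be the images of $V$, $N$ and $\pi^\sigma$. Then (a) and (b) hold for $\pi_g$, with the same $n$.

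\begin{claim}\label{finite}
The subspaces $V_g\subset T$ take only finitely many values.
\end{claim}
\begin{proof}
A homeomorphism acts on $\ker p=\R^\Sigma/\R$ by permuting $\Sigma$. Hence $N_g$ takes only finitely many values, and it suffices to consider those $g$ for which $N_g$ is a fixed space $N'$. The image $\Lambda$ of $\frac1nH^1(Y_0,\Sigma;\mathcal O_K)$ in $H(Y_0)/N'$ is a finitely generated group of $K$-points. It therefore embeds discretely in
\[
\prod_\sigma H(Y_0)/(N')^\sigma.
\]

By (b), the class $x_{g,l}=\pi_g(p(\alpha_{D_l}))$ lies in $\Lambda$. Its component at $\sigma$ is $\pi_g^\sigma(p(\alpha_{D_l}))$. By Claim \ref{energy}, Lemma \ref{flowbox} and the Cauchy--Schwarz inequality, this component has a representative of norm at most $A\sqrt{a/\mu}$. The bound does not depend on $g$ or $\sigma$. Thus the classes $x_{g,l}$ take only finitely many values.

Now $p(V_g)\subset p(T)$ lies in the span of the $p(\alpha_{D_l})$. By (a), $V_g/N'$ is spanned by $x_{g,1},\dots,x_{g,s}$. This proves the claim.
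\end{proof}

If $Y=gX\in\cU$, then $\re\omega_Y\in V_g$, because $V$ contains $V_0$. These surfaces are dense in $\cU$, so their real parts are dense in a nonempty open subset of $T$. By Claim \ref{finite}, this open set lies in a finite union of subspaces $V_g\subset T$. One of them must equal $T$. Hence $\dim V=\dim T_X$, and $V=T_X$.
\end{proof}

\section{Appendix}

Here we prove Theorem \ref{counterexample}. Let $K=\Q(\sqrt2)$, and denote Galois conjugation by a prime. Put
\[
(x_1,x_2,x_3)=(1,\,1,\,\sqrt2),\qquad (y_1,y_2,y_3)=(3-2\sqrt2,\ \sqrt2,\ 3+3\sqrt2).
\]
Form a staircase from five rectangles of sizes
\[
x_1\times y_1,\quad x_1\times y_2,\quad x_2\times y_2,\quad x_2\times y_3,\quad x_3\times y_3,
\]
where the second is above the first, the third is to the right of the second, the fourth is above the third, and the fifth is to the right of the fourth. Let $X$ be obtained by gluing opposite sides of the staircase. All corners are identified to a single zero, so $X\in\cH(4)$. Rotating each rectangle by $\pi$ gives an involution with eight fixed points, so $X\in\cH^{\mathrm{hyp}}(4)$.

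The horizontal cylinders have circumferences $1,\,2,\,1+\sqrt2$ and heights $y_1,y_2,y_3$. Their moduli $3-2\sqrt2$, $\sqrt2/2$ and $3$ are not commensurable, so $X$ is not a lattice surface. Nguyen and Wright \cite{NW} proved that every non-lattice surface in $\cH^{\mathrm{hyp}}(4)$ has dense orbit in that component. Hence $\dim T_X=6$.

The classes $a=\re\omega$ and $b=\im\omega$ have coefficients in $K$. Let $V_0'$ be the plane spanned by $a'$ and $b'$.

\begin{lemma}\label{orthogonal}
The planes $V_0$ and $V_0'$ are orthogonal for $\langle\cdot,\cdot\rangle$.
\end{lemma}
\begin{proof}
Both $b$ and $b'$ are combinations of the classes dual to the horizontal core curves, so $\langle b,b'\rangle=0$. The vertical cylinders give $\langle a,a'\rangle=0$ in the same way. By \eqref{pairing},
\[
\langle a',b\rangle=\sum_ih_ic_i'=(3-2\sqrt2)+2\sqrt2+(3+3\sqrt2)(1-\sqrt2)=0.
\]
Conjugating gives $\langle a,b'\rangle=0$.
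\end{proof}

Any cylinder on $X$ can be made horizontal by a matrix in $\GL^+(2,K)$. This keeps the periods in $K^2$ and does not change $V_0$ or $V_0'$. We use this normalization below and continue to write $a$ and $b$ for the real and imaginary parts.

The next lemma is not new in substance. It combines McMullen's flux argument \cite{McMullen} with a count of invariant components as in \cite{Lindsey}. See \cite{Calta,LN} for related results.

\begin{lemma}\label{periodic}
Every direction on $X$ that contains a cylinder is a union of cylinders and their boundaries.
\end{lemma}
\begin{proof}
Assume that the direction is horizontal. Let $\Gamma$ be the union of the horizontal saddle connections. Each component of $X-\Gamma$ is a cylinder or a minimal component. Since there is only one zero, $\Gamma$ is connected. Hence the complement of its image in the quotient of $X$ by the hyperelliptic involution is a union of disks. A disk covered by a cylinder contains two branch points. A minimal component has positive genus, so the disk that it covers contains at least three. There are only seven branch points other than the image of the zero, and there is at least one cylinder. Thus there is at most one minimal component.

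Suppose that there is one, and call it $Z$. Write $b=\sum h_i\alpha_i+b_Z$, where $b_Z$ is the class of the restriction of $\im\omega$ to $Z$. We have $b'(\gamma_i)=b(\gamma_i)'=0$ for each horizontal core curve. Together with Lemma \ref{orthogonal}, this gives $\langle b',b_Z\rangle=0$.

Let $I$ be a short vertical segment of rational length that starts at the zero and enters $Z$. The first return map $F$ to $I$ is a minimal interval exchange. Its intervals $I_j$ have lengths in $K$, and it translates them by numbers $t_j\in K$. The class $b_Z$ is dual to $\sum|I_j|\delta_j$, where $\delta_j$ is a return path from $I_j$ closed up along $I$, and $b(\delta_j)=-t_j$. Therefore
\[
\sum_j|I_j|\,t_j'=0.
\]

Boshernitzan \cite{Boshernitzan} proved that a minimal interval exchange whose lengths span a $\Q$-vector space of dimension at most two is uniquely ergodic. By the ergodic theorem, $(F^n(x)-x)'=o(n)$ for almost every $x$. The numbers $F^k(x)-x$ are bounded and lie in a finitely generated subgroup of $K$, which is discrete in $\R^2$ under the two embeddings. Hence they take only $o(n)$ values for $0\le k\le n$. The orbit of $x$ is then finite, which contradicts minimality.
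\end{proof}

\begin{proof}[Proof of Theorem \ref{counterexample}]
Let $\cC$ be the set of all cylinders in some direction, normalized to be horizontal. By Lemma \ref{periodic}, $b=\sum h_i\alpha_i$. By Lemma \ref{orthogonal},
\[
0=\langle a',b\rangle=\sum_ih_ic_i'=\sum_im_i\,c_ic_i'.
\]
The coefficients $c_ic_i'$ are rational, so $\sum t_i\,c_ic_i'=0$ for every $t\in R(\cC)$. This says that $a'$ pairs to zero with $\Tw(\cC)$. So does $b'$, since it vanishes on the core curves. Thus $V_0$ and the twist spaces of all $V_0$-classes are orthogonal to the plane $V_0'$. The pairing on the six-dimensional space $H(X)$ is nondegenerate, so $\dim V_1\le4$.
\end{proof}

\end{document}
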